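\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The sharp Cwikel--Lieb--Rozenblum inequality]{The sharp Cwikel--Lieb--Rozenblum inequality for fractional Laplacians of nearly critical order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $(-\Delta)^{s/2}-V$ has at most $\cS^{-N/s}\int_{\R^N}V_+^{N/s}$ negative eigenvalues, where $\cS$ is the best Sobolev constant, whenever $s<N$ is sufficiently close to $N$. This determines the optimal Cwikel--Lieb--Rozenblum constant for an interval of orders in every dimension and confirms the Lieb--Thirring prediction there. We also obtain a remainder term which measures the distance to sums of bubbles, with a constant independent of the number of eigenvalues.
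\end{abstract}

\maketitle

\section{Introduction}

Let $0<s<N$ and $q=\frac{2N}{N-s}$. Our starting point is the fractional Sobolev inequality
\begin{equation}\label{sob}
\|u\|_{s/2}^2:=\int_{\R^N}|\xi|^s|\hat u|^2\,d\xi\ \ge\ \cS\,|u|_q^2,\qquad u\in\mathring H^{s/2}(\R^N),
\end{equation}
where $|\cdot|_p$ is the $L^p$-norm. Lieb \cite{L83} showed that the best constant is
\begin{equation}\label{S}
\cS=2^s\pi^{s/2}\,\frac{\Gamma(\frac{N+s}2)}{\Gamma(\frac{N-s}2)}\Bigl(\frac{\Gamma(N/2)}{\Gamma(N)}\Bigr)^{s/N}
\end{equation}
and that the optimizers are the multiples of the \emph{bubbles}
\begin{equation}\label{bubble}
e_Z(y)=\beta\Bigl(\frac{z}{z^2+|y-x|^2}\Bigr)^{\frac{N-s}2},\qquad Z=(x,z)\in\Hy:=\R^N\times(0,\infty).
\end{equation}
We fix $\beta$ by $|e_Z|_q=1$. The deficit in \eqref{sob} controls the squared distance to the optimizers. This was asked for by Brezis and Lieb \cite{BL85}, and proved by Bianchi and Egnell \cite{BE} for $s=2$ and by Chen, Frank and Weth \cite{CFW} for all $s$. Much of the later work concerns the constant in this remainder term, see \cite{DEFFL,CLT,K,PWW}.

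Inequality \eqref{sob} is the first case of a question about Schr\"odinger operators. For $0\le V\in L^{N/s}(\R^N)$, let $\cN(V)$ be the largest dimension of a subspace of $\mathring H^{s/2}(\R^N)$ on which $\|u\|_{s/2}^2\le\int Vu^2$. The number of negative eigenvalues of $(-\Delta)^{s/2}-V$ is at most $\cN(V)$. By H\"older's inequality, \eqref{sob} says that $\cN(V)\ge1$ is only possible if $\int V^{N/s}\ge\cS^{N/s}$. The Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cw,L76,Ro} states that
\begin{equation}\label{clr}
\cN(V)\le L\int_{\R^N}V^{N/s}\,dx
\end{equation}
for some $L=L(N,s)$. The question is whether each further eigenvalue costs as much as the first one, that is, whether one can take $L=\cS^{-N/s}$.

For $s=2$, Lieb and Thirring \cite{LT} conjectured that the best $L$ is the larger of $\cS^{-N/s}$ and the semiclassical constant. For $N=3$ this is $\cS^{-3/2}$. Glaser, Grosse and Martin \cite{GGM} confirmed the conjecture for radial potentials in dimension four and disproved it for $N\ge7$. For $s=2$, two eigenvalues are known to cost twice as much as one \cite{AH}, and the problem with a prescribed number of eigenvalues is studied in \cite{FGL}. Explicit upper bounds on $L$, including fractional orders, are given in \cite{L76,Da,F,HKRV}; see also the book \cite{FLW}. To our knowledge, the best constant in \eqref{clr} has not been determined for any pair $(N,s)$. We determine it for an interval of orders in each dimension.

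\begin{theorem}\label{main}
For every $N\ge1$ there is $\eps_N>0$ with the following property. If $N-\eps_N<s<N$, then
\begin{equation}\label{sharp}
\cN(V)\le \cS^{-N/s}\int_{\R^N}V^{N/s}\,dx\qquad\text{for all }0\le V\in L^{N/s}(\R^N).
\end{equation}
More precisely, $\inf\{\int V^{N/s}:\cN(V)\ge k\}=k\,\cS^{N/s}$ for every $k\ge1$, and this infimum is attained only for $k=1$.
\end{theorem}

In geometric terms, the $k$-th eigenvalue of the conformally covariant operator of order $s$ is at least $k^{s/N}\cS$ for every metric of unit volume conformal to the round metric on $\Sp^N$, and this is sharp for every $k$. Some restriction on $s$ is necessary. Indeed, as in \cite{GGM}, the potential $\frac{N+s}{N-s}\,\cS e_Z^{q-2}$ has $\cN=N+2$, so \eqref{sharp} fails if $(\frac{N+s}{N-s})^{N/s}<N+2$.

Let us outline the proof. We take the eigenfunctions $\bu=(\psi_1,\dots,\psi_k)$, $k=\cN(V)$, of the Birman--Schwinger operator, orthonormal in $L^2(V/\cS)$. By H\"older's inequality it suffices to show that $\int|\bu|^q\le k$. With a non-sharp constant this follows from Lieb's bound for orthonormal functions \cite{L83b}. We write both $\int|\bu|^q$ and the energy of $\bu$ as integrals over the hyperbolic space $\Hy$ of bubbles. When $N-s$ is small, $q$ is large, and the first integrand is negligible compared with the second unless $e_Z$ is almost an eigenfunction. This step adapts Rumin's frequency splitting \cite{Ru,F}.

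Near the remaining points, which we call peaks, no loss at all is permitted. The key is a commutator estimate. It shows that if $e_Z$ misses being an eigenfunction by an amount $g$, then all the other eigenfunctions are controlled by $g$ on a large ball around $Z$, and that these balls are disjoint. Multiplying by functions adapted to a conformal frame is an idea which we take from Frank and Lieb \cite{FL}. The resulting errors are much smaller than $\min\{1,g/(N-s)\}$. They are absorbed by a version of the remainder term of \cite{CFW} which is uniform as $s\to N$.

The argument also gives a remainder term in \eqref{sharp}. For one eigenvalue, results of this type follow from \cite{BE,CFW}, see \cite{CFL}. The point here is that the constant does not depend on $k$.

\begin{theorem}\label{stab}
Let $N-\eps_N<s<N$. There is $\alpha=\alpha(N,s)>0$ such that for all $0\le V\in L^{N/s}(\R^N)$, with $W=(V/\cS)^{N/s}$ and $k=\cN(V)$,
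\[
\int_{\R^N}W\,dx-k\ \ge\ \alpha\inf_{Z_1,\dots,Z_k\in\Hy}\int_{\R^N}\Bigl(W^{1/2}-\Bigl(\sum_{j=1}^ke_{Z_j}^q\Bigr)^{1/2}\Bigr)^2dx .
\]
\end{theorem}

Section \ref{prel} collects estimates for multipliers and for the extension to $\Hy$. The uniform remainder term in \eqref{sob} is derived in Section \ref{unif}. Theorems \ref{main} and \ref{stab} are proved in Sections \ref{proof} and \ref{rem}.

We have not computed $\eps_N$, and our method does not reach integer orders. In particular, the Lieb--Thirring conjecture for $s=2$, $N=3$ is not settled here. It would be interesting to know whether \eqref{sharp} holds whenever $N-s\le2$.

\section{Preliminaries}\label{prel}

We put $\eps=N-s$, $a=\eps/2$ and $r=N/s$, so that $q=N/a$ and $\frac1r+\frac2q=1$. The letters $C,c$ denote positive constants depending only on $N$, and $A\asymp B$ means $cB\le A\le CB$. We always assume that $\eps\le\frac14$ is sufficiently small, depending on $N$. Note that $\cS\asymp\eps$ and $\beta^q=2^N/|\Sp^N|$.

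Let $H$ be the real space $\mathring H^{s/2}(\R^N)$ with the norm $\|u\|^2=\cS^{-1}\|u\|_{s/2}^2$ and the corresponding scalar product $\la\cdot,\cdot\ra$. Then
\[
|u|_q\le\|u\|,\qquad \|e_Z\|=1,\qquad \la e_Z,u\ra=\int e_Z^{q-1}u .
\]
We equip $\Hy$ with the hyperbolic distance $d$ and the measure $dZ=z^{-N-1}dx\,dz$, and we write $Z^\tau=(x,e^\tau z)$. Conformal maps act unitarily on $H$, and they permute the bubbles by isometries of $\Hy$.

The \emph{frame at $Z$} is the identification of $\R^N$ with $\Sp^N$ by the inverse stereographic projection of $(y-x)/z$. It turns $e_Z^q\,dy$ into the uniform probability measure $\sigma$. If $f=\sum_\ell f_\ell$ is the expansion into spherical harmonics, then (see \cite[Section 2]{CFW})
\begin{equation}\label{frame}
\|fe_Z\|^2=\sum_{\ell\ge0}\Lambda_\ell\int f_\ell^2\,d\sigma,\qquad \Lambda_\ell=\frac{\Gamma(N-a+\ell)\Gamma(a)}{\Gamma(a+\ell)\Gamma(N-a)} .
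\end{equation}
Thus $\Lambda_0=1$, $\Lambda_1=q-1$, and $\Lambda_\ell\asymp\eps^{-1}\ell^s$ for $\ell\ge1$. Moreover $\la e_Z,e_{Z'}\ra=\varphi(d(Z,Z'))$, where $\varphi(t)=\int(\cosh t-\xi_1\sinh t)^{-a}d\sigma(\xi)$. Since the bracket lies between $e^t(1-\xi_1)/2$ and $e^t$,
\begin{equation}\label{phi}
e^{-at}\le\varphi(t)\le(1+C\eps)e^{-at}.
\end{equation}

For a function $\chi$, let $\|\chi\|_*$ be the norm of multiplication by $\chi$ on $H$. This norm is conformally invariant.

\begin{lemma}\label{mult}
{\rm(i)} In any frame, $\|\chi\|_*\le C\eps^{-1/2}\|\chi\|_{H^s(\Sp^N)}$.

{\rm(ii)} If $\chi(y)=F(\log|y|)$, then $\|\chi\|_*\le C(|F|_\infty+\eps^{-1}\|F'\|_{C^N})$. In particular, $\|e_Z/e_{Z'}\|_*\le Ce^{a\,d(Z,Z')}$.

{\rm(iii)} If $u(y)=|y|^{-a}v(\log|y|)$, then $\|u\|^2\le C\int_\R(\eps v^2+\eps^{-1}\sum_{n=1}^N|v^{(n)}|^2)$.
\end{lemma}

\begin{proof}
By \eqref{frame}, $c\|f\|_{H^{s/2}}\le\|fe_Z\|\le C\eps^{-1/2}\|f\|_{H^{s/2}}$. Since $s\ge N-\frac14>\frac N2$, functions in $H^s(\Sp^N)$ are multipliers on $H^{s/2}(\Sp^N)$, uniformly in $s$. This gives (i).

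Write $u(y)=|y|^{-a}v(\log|y|,y/|y|)$, expand $v$ into spherical harmonics of degree $\ell$ on $\Sp^{N-1}$, and take the Fourier transform in the first variable. Then $\|u\|_{s/2}^2$ is diagonalized \cite{Y}, with symbol
\[
2^s\Bigl|\frac{\Gamma(\frac{s+a+\ell+i\eta}2)}{\Gamma(\frac{a+\ell+i\eta}2)}\Bigr|^2\asymp\bigl((\ell+a)^2+\eta^2\bigr)(1+\ell^2+\eta^2)^{\frac s2-1},
\]
where we used $\Gamma(w+1)=w\Gamma(w)$ and Stirling's formula. This gives (iii).

It also gives $\eps\|u\|^2\asymp\sum_\ell((\ell+a)^2[v_\ell]_\ell^2+[v_\ell']_\ell^2)$, where $[\cdot]_\ell$ is the norm with Fourier weight $(1+\ell^2+\eta^2)^{s/2-1}$. By the Leibniz rule, duality and interpolation, $[Fw]_\ell\le C\|F\|_{C^N}[w]_\ell$ uniformly in $\ell$. Since $(Fv_\ell)'=Fv_\ell'+F'v_\ell$ and $\ell+a\ge\eps/2$, the first bound in (ii) follows. For the second we may assume that $Z'=(0,1)$ and $Z=(0,e^t)$, and then $F(\tau)=(\cosh\tau/\cosh(\tau-t))^a$.
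\end{proof}

Next we extend functions to $\Hy$. For $\bv\in H^k$ we set
\[
h=h_\bv(Z)=\la e_Z,\bv\ra\in\R^k,\qquad U=z^{-a}h,\qquad D^nh=z^{a+n}\nabla^nU,
\]
where $\nabla=\nabla_{x,z}$ and $D=D^1$. The function $U$ is the convolution of $\bv$ with the kernel $\beta^{q-1}z^s(z^2+|x|^2)^{-(N+s)/2}$, which has mass $\gamma=1+O(\eps)$. It solves the extension equation $\Delta U+\frac{1-s}z\partial_zU=0$ of \cite{CS}.

Let $m=N+1$. Differentiating $(z^2+|y-x|^2)^{-a}$, we see that for $1\le n\le m$
\begin{equation}\label{der}
\text{each component of $D^nh(Z)$ has the form }\la a\chi e_Z,\bv\ra,
\end{equation}
where $\chi$ is a polynomial on $\Sp^N$, in the frame at $Z$, with bounded degree and coefficients. By Lemma \ref{mult}, $\|a\chi\|_*\le C\sqrt\eps$. Finally, with $b=N+\frac12$, we put
\[
\Theta[\bv](Z)^2=\int_0^\infty e^{-b\tau}|D^mh(Z^\tau)|^2\,d\tau .
\]

\begin{lemma}\label{ident}
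{\rm(i)} If $F\in C^2(\R^k)$ is convex and homogeneous of degree $q$, then
\[
\int_{\R^N}F(\bv)\,dx=\frac1{s\gamma^q}\int_\Hy F''(h)[Dh,Dh]\,dZ,
\]
where the integrand is summed over the $N+1$ partial derivatives.

{\rm(ii)} There is $\kappa\asymp\eps$ such that $\cE[\bv]:=\kappa^{-1}\Theta[\bv]^2$ satisfies $\int_\Hy\cE[\bv]\,dZ=\|\bv\|^2$.

{\rm(iii)} For $Z_0\in\Hy$ and $t\ge0$ we have $\int_{d(Z,Z_0)\ge t}\cE[e_{Z_0}]\,dZ\le Ce^{-\eps t}$.
\end{lemma}

\begin{proof}
(i) Let $M(z)=\int F(U(x,z))\,dx$. The equation for $U$ gives
\[
(zM'-sM)'=z\int F''(U)[\nabla U,\nabla U]\,dx .
\]
In $L^q$ we have $U\to\gamma\bv$ as $z\to0$, $U\to0$ as $z\to\infty$, and $z\partial_zU\to0$ in both limits. It remains to integrate in $z$ and to use $qa=N$.

(ii) We have $\hat U=\gamma\,\omega(z|\xi|)\hat\bv$ with $\omega(y)=2(y/2)^{s/2}K_{s/2}(y)/\Gamma(s/2)$. By Plancherel's theorem,
\[
\int_\Hy|D^mh|^2dZ=\gamma^2\cS\|\bv\|^2\int_0^\infty y^{2m-s-1}\sum_{j=0}^m\binom mj\omega^{(j)}(y)^2\,dy .
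\]
The last integral is $\asymp1$, because $\omega^{(j)}$ decays exponentially and is $O(y^{\min\{0,s-j\}-1/8})$ at zero, uniformly in $s$. Since $dZ=e^{N\tau}dZ^\tau$, we have $\int\Theta^2dZ=2\int|D^mh|^2dZ$.

(iii) Let $Z_0=(0,1)$ and $L=1+z+|x|$, so that $e^{d(Z,Z_0)}\asymp L^2/z$. We have $U=\beta\int(z^2+|x-y|^2)^{-a}e_{Z_0}^{q-1}\,dy$, and hence
\[
z^m|\nabla^mU|\le C\eps z^m\!\int\frac{(1+|y|)^{-N-s}\,dy}{(z+|x-y|)^{m+\eps}}\le C\eps\Bigl(\frac{z^m}{L^{m+\eps}}+\frac{z^s}{L^{N+s}}\Bigr).
\]
Here we distinguished whether or not $z+|x-y|\ge L/4$. Thus $|D^mh|\le C\eps e^{-a\,d(Z,Z_0)}(z/L)^s$. For integers $i,l\ge0$, the set where $L\asymp e^i$ and $L/z\asymp e^l$ has measure at most $Ce^{Nl}$. Since $2s-N\ge\frac12$, summation gives $\int_{d\ge t}|D^mh|^2dZ\le C\eps e^{-\eps t}$ for all real $t$. As $d(Z,Z^\tau)=\tau$, we conclude that $\int_{d\ge t}\Theta^2dZ\le C\eps\int_0^\infty e^{-\tau/2}e^{-\eps(t-\tau)}d\tau$.
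\end{proof}

For $F=|\cdot|^q$, part (i) reads $\int|\bv|^q=\int_\Hy\cI[\bv]\,dZ$ with
\begin{equation}\label{I}
\cI[\bv]=\frac q{s\gamma^q}\,|h|^{q-2}\Bigl(|Dh|^2+(q-2)\Bigl|\frac h{|h|}\cdot Dh\Bigr|^2\Bigr)\ge0 .
\end{equation}
We call $\bv$ \emph{contractive} if $|\la f,\bv\ra|\le\|f\|$ for all $f\in H$. In this case $|h|\le1$ and $|D^nh|\le C$ for $n\le m$. The next lemma compares $\cI$ with $\cE$ pointwise.

\begin{lemma}\label{point}
There is $\theta=\theta(N)>0$ with the following property. Let $\bv$ be contractive, and let $\bw\in H^k$, $Z\in\Hy$ and $B>0$ satisfy $|D^mh_\bw(Z^\tau)|\le Be^{a\tau}$ for all $\tau\ge0$. Then, at the point $Z$,
\begin{equation}\label{pt1}
|h_\bv|^{q-4}|Dh_\bw|^2\le C\eps^{-2}|h_\bv|^{\theta q}\bigl(\cE[\bw]+B^2\cE[\bv]\bigr).
\end{equation}
In particular, everywhere in $\Hy$,
\begin{equation}\label{pt2}
q^2|h_\bv|^{q-4}|Dh_\bv|^2+\cI[\bv]\le C\eps^{-4}|h_\bv|^{\theta q}\,\cE[\bv].
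\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_0\ge0$. We expand $z^{-a}h_\bv$ in the variable $z$ to order $m-1$ around the point $Z^{\tau_0}$. By \eqref{der}, the Taylor polynomial contributes $e^{-a\tau_0}\la(1+a\chi)e_{Z^{\tau_0}},\bv\ra$ to $h_\bv(Z)$, with $\chi$ a bounded polynomial. By \eqref{frame}, $\|(1+a\chi)e_{Z^{\tau_0}}\|^2\le1+C\eps$. Therefore
\[
|h_\bv(Z)|\le(1+C\eps)e^{-a\tau_0}+C\int_0^{\tau_0}|D^mh_\bv(Z^\tau)|\,d\tau\le(1+C\eps)e^{-a\tau_0}+Ce^{b\tau_0/2}\Theta[\bv].
\]
If $\Theta[\bv]\le\eps$, we choose $\tau_0$ with $e^{(b+\eps)\tau_0/2}\Theta[\bv]=\eps$ (or let $\tau_0\to\infty$ if $\Theta[\bv]=0$) and find
\begin{equation}\label{h}
|h_\bv|^q\le C\bigl(\Theta[\bv]/\eps\bigr)^{2N/(b+\eps)} .
\end{equation}
If $\Theta[\bv]>\eps$, this is trivial.

Next, integrating $m-1$ times in $z$ from infinity gives
\[
|Dh_\bw(Z)|\le C\int_0^\infty e^{-(1+a)\tau}|D^mh_\bw(Z^\tau)|\,d\tau\le C\bigl(e^{b\tau_0/2}\Theta[\bw]+Be^{-\tau_0}\bigr)
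\]
for every $\tau_0\ge0$, and also $|Dh_\bw(Z)|\le CB$. Hence $|Dh_\bw|\le C\Theta[\bw]^\vartheta B^{1-\vartheta}$ with $\vartheta=\frac2{b+2}$.

As $\eps\to0$, the number $p=(1-\vartheta)\frac{b+\eps}N$ tends to $\frac{(N+1/2)^2}{N(N+5/2)}<1$. So there is $\theta>0$ with $q-4\ge(\theta+p)q$. By \eqref{h}, $|h_\bv|^{pq}\le C\eps^{-2}\Theta[\bv]^{2(1-\vartheta)}$. Now \eqref{pt1} follows from Young's inequality and $\kappa\le C$. Taking $\bw=\bv$ and $B=C$ gives \eqref{pt2}.
\end{proof}

\section{A uniform remainder term in the Sobolev inequality}\label{unif}

The local part of the following proof is that of \cite{BE,CFW}, with attention to the dependence on $\eps$. In place of the flow used in \cite{DEFFL} to reduce the global problem to the local one, we use a critical point argument.

\begin{proposition}\label{be}
Let $\|u\|\le1$ and $g(u):=1-\sup_Z\la e_Z,u\ra^2$. Then
\[
\int|u|^q\le1-c\min\{1,g(u)/\eps\}.
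\]
\end{proposition}

\begin{proof}
If $u=\sqrt{1-\zeta}\,v$ with $\|v\|=1$, then $g(u)\le\zeta+g(v)$ and $\int|u|^q=(1-\zeta)^{q/2}\int|v|^q$. So we may assume that $\|u\|=1$.

\emph{Step 1.} Let $0<g=g(u)\le\eta\eps$, where $\eta=\eta(N)$ will be small. The supremum is attained at some $Z$, since $e_Z\rightharpoonup0$ as $Z$ leaves compact sets. Up to sign, $u=\sqrt{1-g}\,(1+f)e_Z$, where $\|fe_Z\|^2=g/(1-g)$ and $f$ has no components of degree $0$ or $1$. Put
\[
\mathcal R(x)=(1+x)^q-1-qx-\tfrac12q(q-1)x^2 .
\]
By Taylor's formula, $|1+f|^q\le1+qf+\frac12q(q-1)f^2+\mathcal R(|f|)$, and $\mathcal R(x)/x^3$ is increasing for $x>0$. Define $\lambda\ge1$ by $\lambda^2\|fe_Z\|^2=\eps$. The Sobolev inequality for $(1\pm\lambda f)e_Z$ gives $\int(1+\lambda|f|)^qd\sigma\le2(1+\eps)^{q/2}\le C$. Hence
\[
\int\mathcal R(|f|)\,d\sigma\le\lambda^{-3}\int\mathcal R(\lambda|f|)\,d\sigma\le C(g/\eps)^{3/2}.
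\]
By \eqref{frame}, $(q-1)\int f^2d\sigma\le\frac{\Lambda_1}{\Lambda_2}\|fe_Z\|^2$, and $\frac{\Lambda_1}{\Lambda_2}=\frac{1+a}{N+1-a}\le\frac23$. Altogether, if $\eta$ is small,
\[
\int|u|^q\le\exp\Bigl(-\frac q2\,g+\frac q3\,\frac g{1-g}+C(g/\eps)^{3/2}\Bigr)\le1-c\,g/\eps .
\]

\emph{Step 2.} Fix $\eps$, and let $\Lambda$ be the supremum of $\int|u|^q$ on the closed set $\{\|u\|=1,\ g(u)\ge\eta\eps\}$. We claim that $\Lambda\le\max\{1-c\eta,\frac12\}$, with $c$ from Step 1. Suppose not. Then, by Step 1, almost maximizers lie in the relative interior of this set. Ekeland's principle gives a maximizing sequence with $\Lambda u_n-K(|u_n|^{q-2}u_n)\to0$ in $H$, where $K=\cS(-\Delta)^{-s/2}$.

By \cite{Ge}, after translations and dilations we may assume that $u_n\to v\ne0$ weakly and almost everywhere. Then $\Lambda v=K(|v|^{q-2}v)$, so $\Lambda\|v\|^2=\int|v|^q\le\|v\|^q$. The Brezis--Lieb lemma \cite{BL83} gives $\Lambda(1-\|v\|^2)\le(1-\|v\|^2)^{q/2}$. If $\|v\|<1$, both $\|v\|^2$ and $1-\|v\|^2$ would be at least $\Lambda^{2/(q-2)}>\frac12$. Hence $u_n\to v$ strongly, and $g(v)\ge\eta\eps$.

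Let $A_\pm=\int v_\pm^q$. Since $K$ has a positive kernel, the dual form of \eqref{sob} gives
\[
\Lambda A_\pm\le\int v_\pm^{q-1}Kv_\pm^{q-1}\le A_\pm^{2-2/q}.
\]
So each $A_\pm$ is either zero or at least $\Lambda^{q/(q-2)}>\Lambda/2$. As $A_++A_-=\Lambda$, the function $v$ has one sign. By the classification of positive $L^q$-solutions of $\Lambda v=Kv^{q-1}$ in \cite{CLO,Li}, we have $v=\pm e_Z$ for some $Z$. This contradicts $g(v)>0$.
\end{proof}

\section{Proof of the sharp CLR inequality}\label{proof}

Let $0\le V\in L^r$, and define the compact operator $T\ge0$ on $H$ by
\[
\la u,Tv\ra=\cS^{-1}\int Vuv .
\]
The projection $\Pi=1_{[1,\infty)}(T)$ has rank $k=\cN(V)$, and we assume that $k\ge1$. Let $\bu=(\psi_1,\dots,\psi_k)$ consist of eigenfunctions spanning its range, with $\la\psi_i,T\psi_j\ra=\delta_{ij}$. Put $G=T^{-1}\Pi=\sum_i\la\psi_i,\cdot\ra\psi_i$. Then $0\le G\le\Pi$, and
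\begin{equation}\label{basic}
\cS^{-1}\!\int V|\bu|^2=k,\qquad\|\bu\|^2=\operatorname{Tr}G\le k,\qquad|\la f,\bu\ra|^2=\la f,Gf\ra\le\|\Pi f\|^2 .
\end{equation}
In particular, $\bu$ is contractive. We define
\[
g(Z)=1-|h_\bu(Z)|^2=\la e_Z,(1-G)e_Z\ra .
\]
Both $\|(1-G)e_Z\|^2$ and $\|(1-\Pi)e_Z\|^2$ are at most $g(Z)$.

The fact that $T$ comes from a potential enters through the identity $T\chi=\chi^*T$. It holds for every multiplier $\chi$, where $\chi^*$ is the adjoint in $H$.

\begin{lemma}\label{comm}
Let $e=e_Z$, $\|\chi\|_*<\infty$ and $\bar\chi=\int\chi e^q$. Then
\[
\|\Pi(\chi-\bar\chi)e\|\le C\sqrt{g(Z)}\,\|\chi\|_*\qquad\text{and}\qquad\|\chi^*e\|\le\|\chi e\| .
\]
\end{lemma}

\begin{proof}
We work in the frame at $Z$. Let $R$ multiply spherical harmonics of degree $\ell$ by $\Lambda_\ell^{-1}$. Since $\la e,\chi fe\ra=\int\chi f\,d\sigma$, we have $\chi^*e=(R\chi)e$, which gives the second inequality.

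Next, $\Pi\chi G=GT\chi G=G\chi^*\Pi$. Applying this to $e$ and replacing $Ge$ and $\Pi e$ by $e$, we get
\begin{equation}\label{iter}
\|\Pi\chi e\|\le\|\Pi(R\chi)e\|+2\sqrt{g(Z)}\,\|\chi\|_* .
\end{equation}
As $\|\chi-\bar\chi\|_*\le2\|\chi\|_*$, we may assume that $\bar\chi=0$. Then, for $n\ge1$,
\[
\|R^n\chi\|_{H^s}\le(C\eps)^n\|\chi\|_{L^2(\sigma)}\le(C\eps)^n\|\chi\|_* .
\]
By Lemma \ref{mult}(i), $\sum_{n\ge0}\|R^n\chi\|_*\le C\|\chi\|_*$. The first inequality follows by iterating \eqref{iter}.
\end{proof}

For a point $Z_0$ with $g_0=g(Z_0)<1$ we split
\[
\bu=u\,\bn+\bu',\qquad\bn=\frac{h_\bu(Z_0)}{|h_\bu(Z_0)|},\qquad u=\bn\cdot\bu .
\]
Then $\|u\|\le1$, $\la e_{Z_0},u\ra=\sqrt{1-g_0}$ and $\la e_{Z_0},\bu'\ra=0$. In particular $\|u-\sqrt{1-g_0}\,e_{Z_0}\|^2\le g_0$. With $t=d(Z,Z_0)$, it follows that
\begin{equation}\label{hu}
\bigl|h_u(Z)-\sqrt{1-g_0}\,\varphi(t)\bigr|\le\sqrt{g_0(1-\varphi(t)^2)} .
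\end{equation}
By \eqref{basic} and Lemma \ref{comm}, $|\la\chi e_{Z_0},\bu'\ra|\le C\sqrt{g_0}\|\chi\|_*$ for every multiplier $\chi$. Together with Lemma \ref{mult}(ii) and \eqref{der}, this gives
\begin{equation}\label{rest}
|h_{\bu'}(Z)|\le C\sqrt{g_0}\,e^{at},\qquad|D^nh_{\bu'}(Z)|\le C\sqrt{\eps g_0}\,e^{at}\quad(1\le n\le m).
\end{equation}

We now define the peaks. The set $P=\{g\le\eps^{3/4}\}$ is compact. Let $Z_0,Z\in P$ with $t=d(Z,Z_0)\le4/\eps$. By \eqref{hu} and \eqref{rest},
\[
1-\eps^{3/4}\le h_u(Z)^2+|h_{\bu'}(Z)|^2\le1-\tfrac12(1-\varphi(t)^2)+C\eps^{3/4}.
\]
By \eqref{phi}, this forces $t\le t_0:=C_0\eps^{-1/4}$, with $C_0=C_0(N)$. Hence $P$ consists of finitely many compact classes of diameter at most $t_0$, at mutual distance greater than $4/\eps$.

Let $Z_1,\dots,Z_n$ (possibly $n=0$) be minimum points of $g$ on these classes. We write $e_j=e_{Z_j}$ and $g_j=g(Z_j)$, and we let $\bu=u_j\bn_j+\bu_j'$ be the splitting at $Z_j$. If $d(Z,Z_j)\le4/\eps$, then $h_{u_j}(Z)^2\le1-g(Z)\le1-g_j$. By \eqref{phi} and \eqref{hu},
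\begin{equation}\label{far}
|h_{u_j}(Z)|\le\tfrac14\qquad\text{if }d(Z,Z_j)>4/\eps .
\end{equation}
Thus $\sup_Zh_{u_j}(Z)^2=1-g_j$, and Proposition \ref{be} yields
\begin{equation}\label{gain}
\int|u_j|^q\le1-c\min\{1,g_j/\eps\}.
\end{equation}

If some $g_j$ vanishes, then $\bu'_j=0$ by \eqref{rest}. In that case $k=n=1$ and $\bu=\pm e_1$, and \eqref{key} and \eqref{dist} below are trivial. We therefore assume from now on that all $g_j$ are positive.

\begin{lemma}\label{disj}
There is $c_0=c_0(N)\in(0,1)$ such that the balls $B_j=\{d(\cdot,Z_j)\le t_j\}$, with radii given by $g_je^{\eps t_j}=c_0$, are pairwise disjoint.
\end{lemma}

\begin{proof}
For fixed $c_0$ and small $\eps$ we have $t_j\ge2/\eps$. Suppose that $\delta:=d(Z_i,Z_j)\le t_i+t_j$ for some $i\ne j$, and recall that $\delta>4/\eps$. Put $t=\min\{t_j,\delta-2/\eps\}$. Then $t\ge2/\eps$ and
\begin{equation}\label{small}
\sqrt{g_j}\le\sqrt{c_0}\,e^{-at},\qquad\sqrt{g_i}\le\sqrt{c_0}\,e^{-a(\delta-t)}.
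\end{equation}
After a conformal map, $Z_j=(0,1)$ and $Z_i=(0,e^\delta)$. Let $\chi=F(\tau)$ with $\tau=\log|y|$, where $0\le F\le1$, $F=1$ for $\tau\le t$, $F=0$ for $\tau\ge t+1/\eps$, and $\|F'\|_{C^N}\le C\eps$. Since $|y|^ae_j=\beta(2\cosh\tau)^{-a}$ and $|y|^ae_i=\beta(2\cosh(\tau-\delta))^{-a}$, Lemma \ref{mult} gives
\[
\|\chi\|_*\le C,\qquad\|\chi e_i\|\le Ce^{-a(\delta-t)},\qquad\|(1-\chi)e_j\|\le Ce^{-at}.
\]

The measures $e_j^q\,dy$ and $e_i^q\,dy$ have densities $\asymp e^{-N|\tau|}$ and $\asymp e^{-N|\tau-\delta|}$ in the variable $\tau$. Moreover $e_i/e_j\ge e^{-a\delta}$ and $e_j/e_i\le Ce^{-a\delta+\eps|\tau-\delta|}$. Hence
\begin{equation}\label{wr}
\la e_j,\chi e_i\ra-\la\chi e_j,e_i\ra=\int\chi\frac{e_i}{e_j}\,e_j^q-\int\chi\frac{e_j}{e_i}\,e_i^q\ge\tfrac12e^{-a\delta}.
\end{equation}

On the other hand, $\la\chi Ge_j,\Pi e_i\ra=\la\Pi e_j,\chi Ge_i\ra$, since both sides are equal to $\cS^{-1}\int V\chi\,(Ge_i)(Ge_j)$. Write $Ge_l=e_l-v_l$ and $\Pi e_l=e_l-w_l$, so that $\|v_l\|,\|w_l\|\le\sqrt{g_l}$. Then the left side of \eqref{wr} equals
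\[
\la w_j,\chi e_i\ra-\la\chi v_j,e_i\ra+\la e_j,\chi v_i\ra-\la\chi e_j,w_i\ra+O(\sqrt{g_ig_j}).
\]
By the second inequality in Lemma \ref{comm}, the first two terms are $O(\sqrt{g_j}\|\chi e_i\|)$. For the same reason, replacing $\chi$ by $1$ in the next two terms causes an error $O(\sqrt{g_i}\|(1-\chi)e_j\|)$. Finally, $|\la e_j,v_i\ra|$ and $|\la e_j,w_i\ra|$ are at most $\sqrt{g_ig_j}$, by the Cauchy--Schwarz inequality for $1-G$ and $1-\Pi$. By \eqref{small}, the total is at most $C\sqrt{c_0}\,e^{-a\delta}$. This contradicts \eqref{wr} if $c_0$ is small.
\end{proof}

The following proposition is the main estimate of the paper.

\begin{proposition}\label{keyprop}
With the above notation,
\begin{equation}\label{key}
k-\int|\bu|^q\ \ge\ \frac12|k-n|+c\sum_{j=1}^ng_j .
\end{equation}
\end{proposition}

\begin{proof}
Let $O=\Hy\setminus\bigcup_jB_j$, and put
\[
X=\int_O\cE[\bu]\,dZ+\sum_j\int_{B_j}\cE[\bu_j']\,dZ,\qquad\Sigma=\sum_j\min\{1,g_j/\eps\}.
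\]
Note that $\sum_jg_j\le\eps^{3/4}\Sigma$.

\emph{Step 1: counting.} By Lemma \ref{ident}(ii) and (iii),
\begin{equation}\label{tail}
\int_{d(Z,Z_j)\ge t}\cE[u_j]\,dZ\le C(e^{-\eps t}+g_j).
\end{equation}
Since $\|u_j\|^2\ge1-g_j$, it follows that $\int_{B_j}\cE[u_j]\,dZ\ge1-Cg_j$. We have $\cE[\bu]=\cE[u_j]+\cE[\bu_j']$ pointwise, so Lemma \ref{disj} and \eqref{basic} give
\begin{equation}\label{count}
0\le X\le k-n+C\eps^{3/4}\Sigma .
\end{equation}

\emph{Step 2: away from the peaks.} If $d(Z,Z_j)>t_0$ for all $j$, then $|h_\bu(Z)|^2\le1-\eps^{3/4}$. Therefore
\begin{equation}\label{exp}
|h_\bu(Z)|^{\theta q}\le e^{-c\eps^{-1/4}}|h_\bu(Z)|,
\end{equation}
and the exponential is smaller than any power of $\eps$. In particular, \eqref{pt2} shows that $\cI[\bu]\le\frac12\cE[\bu]$ in $O$.

\emph{Step 3: comparison in $B_j$.} We fix $j$ and drop it from $u_j$, $\bu_j'$ and $g_j$. We write $t=d(Z,Z_j)$ and $\varrho=|h_{\bu'}|/|h_\bu|$. We have
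\[
\Bigl|\frac{h_\bu}{|h_\bu|}\cdot Dh_\bu\Bigr|\le|Dh_u|+\varrho|Dh_{\bu'}|,\qquad|h_\bu|^{q-2}-|h_u|^{q-2}\le\frac q2\varrho^2|h_\bu|^{q-2}.
\]
We insert this into \eqref{I} and use $2q\varrho|Dh_u||Dh_{\bu'}|\le q^2\varrho^2|Dh_u|^2+|Dh_{\bu'}|^2$. The result is
\begin{equation}\label{diff}
\cI[\bu]-\cI[u]\le C|h_\bu|^{q-2}\Bigl(q^3\varrho^2|Dh_u|^2+q(1+q\varrho^2)|Dh_{\bu'}|^2\Bigr).
\end{equation}

\emph{Step 4: the region $t\le t_0$.} Here $h_u\ge\frac12$ by \eqref{hu}, and $|Dh_{\bu'}|^2\le C\eps g$ by \eqref{rest}. The hyperbolic gradient of $h_{\bu'}$ is bounded by $|Dh_{\bu'}|+a|h_{\bu'}|\le C\sqrt{\eps g}$, and $h_{\bu'}(Z_j)=0$. Hence $q\varrho^2\le Cgt_0^2\le1$, and so $|h_\bu|^{q-2}\le Ch_u^q$. Now \eqref{diff} becomes
\[
\cI[\bu]-\cI[u]\le Cgt_0^2\,\cI[u]+Cg\,h_u^q .
\]
We have $\int_\Hy\cI[u]\,dZ\le1$. Moreover $\int|h_u(x,z)|^qz^{-N}dx\le\gamma^q\le C$ for each $z$, by Young's convolution inequality. In our region $\log z$ ranges over an interval of length $2t_0$. Therefore
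\[
\int_{t\le t_0}(\cI[\bu]-\cI[u])\,dZ\le Cgt_0^2\le C\eps^{1/4}\min\{1,g/\eps\}.
\]

\emph{Step 5: the region $A=\{t_0<t\le t_j\}$.} By \eqref{diff},
\[
\cI[\bu]-\cI[u]\le Cq^3|h_\bu|^{q-4}\bigl(|h_{\bu'}|^2|Dh_\bu|^2+|Dh_{\bu'}|^2\bigr).
\]
To the first term we apply \eqref{rest} and \eqref{pt2}. To the second we apply \eqref{pt1} with $\bw=\bu'$ and $B^2=Cge^{\eps t}$, which is admissible by \eqref{rest}. Since $ge^{\eps t}\le1$, and since \eqref{exp} holds in $A$, we obtain
\[
\cI[\bu]-\cI[u]\le C\eps^{-5}e^{-c\eps^{-1/4}}\Bigl(\cE[\bu']+g\,e^{\eps t}|h_\bu|\,\cE[u]\Bigr).
\]
Consider the shell $l\le\eps t<l+1$, where $l$ is an integer with $0\le l\le\eps t_j$. On it, $|h_\bu|\le C(e^{-l/2}+\sqrt g\,e^{l/2})$ by \eqref{hu} and \eqref{rest}. By \eqref{tail}, the integral of $e^{\eps t}\cE[u]$ over the shell is at most $C$. Summing over $l$ gives $\int_Ae^{\eps t}|h_\bu|\,\cE[u]\,dZ\le C$. Consequently,
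\[
\int_A(\cI[\bu]-\cI[u])\,dZ\le\frac12\int_A\cE[\bu']\,dZ+g .
\]

\emph{Step 6: conclusion.} Since $\cI\ge0$, we have $\int_{B_j}\cI[u_j]\,dZ\le\int|u_j|^q$. Steps 2, 4 and 5 and \eqref{gain} therefore give
\[
\int|\bu|^q\le\sum_j\int|u_j|^q+C\eps^{1/4}\Sigma+\frac X2\le n-c\Sigma+\frac X2 .
\]
By \eqref{count}, $k-\int|\bu|^q\ge\frac12(k-n)+\frac34c\Sigma$, and also $n-k\le C\eps^{3/4}\Sigma$. This implies \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W=(V/\cS)^r$ and $\nu=2/q\le\frac12$. For $A,B\ge0$, the arithmetic-geometric mean inequality gives $A^{1-\nu}B^\nu\le(1-2\nu)A+2\nu\sqrt{AB}$, that is,
\[
A^{1-\nu}B^\nu\le(1-\nu)A+\nu B-\nu(\sqrt A-\sqrt B)^2 .
\]
We take $A=W$ and $B=|\bu|^q$ and integrate. By \eqref{basic},
\begin{equation}\label{young}
\int W-k\ \ge\ \frac\nu{1-\nu}\Bigl(k-\int|\bu|^q+\int\bigl(W^{1/2}-|\bu|^{q/2}\bigr)^2\Bigr).
\end{equation}
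Together with \eqref{key}, this proves \eqref{sharp}. Equality forces $n=k$ and $g_j=0$ for all $j$, and hence $k=1$. For $k=1$, equality does hold for $V=\cS e_Z^{q-2}$.

Finally, let $k\ge1$, $\eta>0$ and $V=(1+\eta)\cS\max_{j\le k}e_{(x_j,1)}^{q-2}$. Then $\int V^r\le(1+\eta)^rk\cS^r$. As the mutual distances of the $x_j$ tend to infinity, the functions $e_{(x_j,1)}$ become orthogonal both in $H$ and in $L^2(V)$. Each of them satisfies $\int Ve_{(x_j,1)}^2\ge(1+\eta)\cS$. Hence $\cN(V)\ge k$ when the $x_j$ are far enough apart.
\end{proof}

\section{The remainder term in the CLR inequality}\label{rem}

Theorem \ref{stab} is trivial for $k=0$, so we keep the setting of Section \ref{proof}. We first show that the functions $u_j$ hardly overlap.

\begin{lemma}\label{overlap}
We have $\int\max_j|u_j|^q\ge\sum_j\bigl(\int|u_j|^q-g_j\bigr)$.
\end{lemma}

\begin{proof}
Let $B_j'=\{d(\cdot,Z_j)<t_j/4\}$. By \eqref{far}, $|\bn_i\cdot\bn_j|\le\frac12$ for $i\ne j$. By \eqref{hu} and \eqref{rest}, $h_{u_j}>0$ and $|h_{\bu_j'}|\le\frac14h_{u_j}$ in $B_j'$. So $|h_{u_i}|\le\frac34h_{u_j}$ in $B_j'$ for all $i\ne j$.

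We apply Lemma \ref{ident}(i) to $\bu$ with $F(\mathbf y)=(\sum_j|\bn_j\cdot\mathbf y|^p)^{q/p}$ and let $p\to\infty$. The integrand is nonnegative, and it converges to $\cI[u_j]$ in $B_j'$. By Fatou's lemma,
\[
\int\max_j|u_j|^q\ge\sum_j\int_{B_j'}\cI[u_j]\,dZ .
\]
Outside $B_j'$ we have $|h_{u_j}|\le Cg_j^{1/8}$ by \eqref{hu}. Since $g_j\le\eps^{3/4}$, inequality \eqref{pt2} gives $\cI[u_j]\le g_j\cE[u_j]$ there. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
For nonnegative $A,B\in L^1(\R^N)$, put $\Delta(A,B)=\int(\sqrt A-\sqrt B)^2$. Then $\sqrt\Delta$ is a metric, and $\Delta(A,B)\le\int(A-B)$ if $A\ge B$.

By convexity, $\int|u_j|^q\ge1+q\la e_j,u_j-e_j\ra\ge1-qg_j$. Since $|\bu|\ge\max_j|u_j|$ and $\int|\bu|^q\le k$, Lemma \ref{overlap} gives
\[
\Delta\bigl(|\bu|^q,\max_j|u_j|^q\bigr)\le k-n+(q+1)\sum_jg_j,\qquad\Delta\Bigl(\sum_j|u_j|^q,\max_j|u_j|^q\Bigr)\le\sum_jg_j .
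\]
Next, $|u_j-e_j|_q^2\le\|u_j-e_j\|^2\le2g_j$. By the triangle inequality in $\R^n$ and H\"older's inequality,
\[
\Delta\Bigl(\sum_j|u_j|^q,\sum_je_j^q\Bigr)\le\sum_j\int\bigl(|u_j|^{q/2}-e_j^{q/2}\bigr)^2\le q^2\sum_jg_j .
\]
Adding or deleting $|k-n|$ bubbles changes $\sum_je_j^q$ by at most $|k-n|$ with respect to $\Delta$. Hence there are $Z_1,\dots,Z_k\in\Hy$ such that
\begin{equation}\label{dist}
\Delta\Bigl(|\bu|^q,\sum_{j=1}^ke_{Z_j}^q\Bigr)\le Cq^2\Bigl(|k-n|+\sum_{j=1}^ng_j\Bigr).
\end{equation}
The theorem follows from \eqref{dist}, \eqref{key} and \eqref{young}.
\end{proof}

\end{document}
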